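# The Chapman–Enskog series for hard spheres: factorial divergence and exponential accuracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-order behaviour of the Chapman–Enskog expansion of the nonlinear hard-sphere Boltzmann equation. For all analytic fluid fields its coefficients are $O(C^n n!)$. This growth is attained: the series for the stress tensor diverges factorially for almost every flow in very general finite-dimensional families, including sinusoidal flows of arbitrarily small amplitude. Nevertheless, the series truncated at order $\sim1/\varepsilon$ recovers small analytic solutions from their five fluid moments with error $O(e^{-ct/\varepsilon})$. No closure can improve the form of this rate. For non-analytic data in the Navier–Stokes regime we prove an exponential estimate valid for all large times.

## 1. The problem and previous results

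Consider the Boltzmann equation for hard spheres in three dimensions,
$$
\partial_tF+v\cdot\nabla_xF=\varepsilon^{-1}Q(F,F),
$$
$$
Q(F,G)=\tfrac12\iint|(v-v_*)\cdot\omega|\,(F'G_*'+G'F_*'-FG_*-GF_*)\,d\omega\,dv_* .
$$
The Chapman–Enskog method [1] writes $F$ as a formal series $\sum\varepsilon^nF_n[\rho,u,T]$ in the derivatives of its density, velocity and temperature. Successive truncations give the Euler, Navier–Stokes and Burnett equations. Two classical questions are whether this series converges, and how accurately the fluid fields determine $F$. The survey of Gorban and Karlin [2] treats them as part of Hilbert's sixth problem.

The best previous results known to me are as follows.

* **Linearized equation.** Grad [3] proved asymptotic validity. McLennan [4] proved that for hard spheres the series *converges* at small wave numbers; see also Ellis and Pinsky [5].
* **Nonlinear equation.** Nishida [6] and Ukai and Asano [7] proved the Euler limit for small analytic data. Caflisch [8], Lachowicz [9] and Guo [10] justified expansions of fixed finite order, with errors that are powers of $\varepsilon$.
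* **Divergence in models.** Santos, Brey and Dufty [11] proved divergence for shear flow in a BGK model. Denicol and Noronha [12] found it in a relativistic relaxation model. For a linear BGK model, Kogelbauer and Karlin [13] showed factorial divergence and Kooshkbaghi [14] showed Borel summability. For Maxwell molecules the moment equations of affine flows close, so the series can be studied explicitly [15]. They do not close for hard spheres.
* **Generic nonlinear flows.** Heller, Serantes, Spaliński, Svensson and Withers [16] gave numerical evidence of factorial divergence in Israel–Stewart models and raised the question of its genericity.
* **Hydrodynamic manifolds.** Kogelbauer [17] recently constructed an exact nonlinear hydrodynamic manifold for a BGK model that conserves only mass.

To my knowledge, for the nonlinear hard-sphere equation itself there has been no proof of divergence, no factorial upper bound, and no exponentially accurate closure theorem. We prove all three.

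## 2. Setting and results

### 2.1 Classical facts

Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and write $F=M+\sqrt M f$. Put
$$
\Gamma(f,g)=M^{-1/2}Q(\sqrt Mf,\sqrt Mg),\qquad Lf=-2\Gamma(\sqrt M,f),\qquad \mathcal D=\partial_t+v\cdot\nabla_x .
$$
The equation becomes
$$
\varepsilon\mathcal Df+Lf=\Gamma(f,f).\tag{1}
$$

Let $X_\beta$ be the space of continuous complex functions with $(1+|v|)^\beta f(v)\to0$ at infinity, with the weighted supremum norm. Set $X=X_3$, $Y=X_2$ and $H=L^2(\mathbb R^3)$, so that $X\subset Y\subset H$. Let $P$ be the orthogonal projection onto
$$
\mathcal N=\operatorname{span}\{\sqrt M,\ v_i\sqrt M,\ |v|^2\sqrt M\}.
$$
Put $P^\perp=1-P$, $X^\perp=P^\perp X$ and $Y^\perp=P^\perp Y$. An unmarked norm is that of $X$. The letters $c,C$ denote positive constants, absolute unless stated otherwise.

We use four standard facts. The first three go back to Grad [3], and the last is in Kawashima [18]; see also [19, Ch. 3] and [20, Ch. 7].

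* **(G1)** $L=\nu-K$, where $\nu$ is continuous and $c(1+|v|)\le\nu(v)\le C(1+|v|)$. The operator $K$ is bounded $H\to X_0$ and $X_\beta\to X_{\beta+1}$ for $\beta\ge0$.
* **(G2)** $L$ is self-adjoint on $H$, its kernel is $\mathcal N$, and $\langle Lf,f\rangle\ge c_0\|P^\perp f\|_H^2$.
* **(G3)** $\Gamma:X\times X\to Y^\perp$ is bounded.
* **(G4)** $\|e^{-s(L+i\xi\cdot v)}\|_{H\to H}\le Ce^{-c_0s\min(|\xi|^2,1)}$ for $s\ge0$ and $\xi\in\mathbb R^3$.

The bounds in (G1) and (G3) are usually stated in weighted $L^\infty$ spaces. They pass to $X_\beta$ by density of compactly supported continuous functions.

Applying (G1) twice to $g=\nu^{-1}(Kg+Lg)$ and using (G2) shows that $L:X^\perp\to Y^\perp$ is an isomorphism. Hence so is $L-2\Gamma(g,\cdot)$ for small $g\in X$. Multiplication by $v_i$ is bounded from $X$ to $Y$.

### 2.2 The Chapman–Enskog coefficients

The vector $w=Pf\in\mathcal N$ encodes the five conserved moments. Let $M+\sqrt M\,m(w)$ be the Maxwellian with these moments. The map $m$ is holomorphic from a neighbourhood of $0$ in $\mathcal N$ to $X$, and
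$$
m(0)=0,\qquad Pm(w)=w,\qquad Lm=\Gamma(m,m).
$$

Put $f_0[w]=m(w)$. For $n\ge1$ define $f_n[w]\in X^\perp$ by the usual recursion
$$
\big(L-2\Gamma(m(w),\cdot)\big)f_n=\sum_{j=1}^{n-1}\Gamma(f_j,f_{n-j})-v\cdot\nabla_xf_{n-1}-\sum_{j=0}^{n-1}\partial_t^{(j)}f_{n-1-j}.\tag{2}
$$
Here $\partial_t^{(j)}$ acts by the chain rule, commutes with $\nabla_x$, and satisfies $\partial_t^{(j)}w=-P(v\cdot\nabla_xf_j)$.

The right side of (2) is annihilated by $P$, so the recursion is uniquely solvable for $w$ in a fixed small ball. By induction, $f_n$ is a polynomial in the derivatives of $w$, with $X$-valued coefficients holomorphic in $w$. Each monomial contains exactly $n$ derivatives. We write
$$
\mathrm{CE}_N[w]=\sum_{n=0}^N\varepsilon^nf_n[w].
$$

For $n\ge1$ put $F_n=\sqrt Mf_n$. Fields near any other state $(\rho_0,u_0,T_0)$ reduce to this case by Galilean and scaling covariance:
$$
F_n[\rho,u,T](x,v)=\rho_0^{1-n}T_0^{-3/2}\,F_n\Big[\frac\rho{\rho_0},\frac{u-u_0}{\sqrt{T_0}},\frac T{T_0}\Big]\Big(x,\frac{v-u_0}{\sqrt{T_0}}\Big).\tag{3}
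$$
The $n$th coefficient of the stress tensor is
$$
\Pi_n=\int(v-u)\otimes(v-u)\,F_n\,dv .
$$

### 2.3 Results

Let $\Delta_R(x_0)\subset\mathbb C^3$ be the open polydisc of radius $R$ about $x_0$. The constants $\delta_0,\delta_1,\kappa,\kappa'>0$ below are absolute.

**Theorem 1 (upper bound).** If $w:\Delta_R(x_0)\to\mathcal N$ is holomorphic and $\|w\|\le\delta\le\delta_0$, then
$$
\|f_n[w](x)\|\le C\delta\,(C/R)^n\,n!\qquad(n\ge0,\ x\in\Delta_{R/10}(x_0)).
$$
Consequently, for arbitrary real-analytic fields with $\rho,T>0$, we have $\limsup_n(|\Pi_n(x_0)|/n!)^{1/n}<\infty$ at every point.

**Theorem 2 (divergence).** Let $\rho>0$, $u$ and $T>0$ be smooth near $x_0$. Let $V$ be a finite-dimensional real space of smooth vector fields. Assume that the matrices $\nabla\varphi(x_0)$, $\varphi\in V$, include the identity and some symmetric traceless $S\ne0$. Then for Lebesgue-almost every $\varphi\in V$,
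$$
\limsup_{n\to\infty}\Big(\frac{|\Pi_n[\rho,u+\varphi,T](x_0)|}{n!}\Big)^{1/n}>0 .
$$
In particular, $\sum\varepsilon^n\Pi_n$ diverges at $x_0$ for every $\varepsilon\ne0$.

For example, take
$$
\rho=T=1,\qquad u=(A_1\sin x_1,\ A_2\sin x_2,\ A_3\sin x_3).
$$
Theorem 2 applies wherever all $\cos x_i\ne0$. By Theorem 1 and Fubini's theorem, for almost every $A\in\mathbb R^3$ the limsup is positive and finite at almost every $x$. The linearized series for these same fields converges for small $\varepsilon$ [4], so this divergence is a nonlinear effect.

The next theorem is local. It does not require well-prepared data.

**Theorem 3 (exponential closure).** Let $\varepsilon,R,\ell>0$ and $\mathcal I=[t_0-\ell,t_0]$. Let $x\mapsto f(\cdot,x)$ be holomorphic from $\Delta_R(x_0)$ to $C(\mathcal I;X)\cap C^1(\mathcal I;Y)$. Suppose that on $\mathcal I\times\Delta_R(x_0)$,
$$
\|f\|\le\delta\le\delta_0,\qquad\varepsilon\mathcal Df+Lf-\Gamma(f,f)=E,\qquad PE=0,\qquad\|E\|_Y\le\vartheta .
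$$
Then for $N=\lfloor\kappa R/\varepsilon\rfloor$ and $x\in\Delta_{R/40}(x_0)$,
$$
\big\|f(t_0,x)-\mathrm{CE}_N[Pf(t_0)](x)\big\|\le C\big(\delta e^{-c\min(\ell,R)/\varepsilon}+\vartheta\big).
$$

On $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ put $\|f\|_\sigma=\sum_{k\in\mathbb Z^3}e^{\sigma|k|}\|\hat f(k)\|$. Let $f^\flat$ be the part of $f$ with frequencies $|k|\le1/\varepsilon$.

**Theorem 4 (the Cauchy problem).** Let $0<\varepsilon\le1$.

**(a)** If $\sigma>0$ and $\|f^{\rm in}\|_\sigma\le\delta_1$, then (1) has a solution with datum $f^{\rm in}$ for $0\le t\le c\sigma$. With $N=\lfloor\kappa\sigma/(4\varepsilon)\rfloor$, it satisfies
$$
\sup_x\big\|f(t)-\mathrm{CE}_N[Pf(t)]\big\|\le C\|f^{\rm in}\|_\sigma\,e^{-ct/\varepsilon}.
$$
Conversely, any rule that reconstructs $f(t)$ from $Pf(t)$ has error at least $ce^{-Ct/\varepsilon}$ on one of these solutions.

**(b)** If $\|f^{\rm in}\|_0\le\delta_1\varepsilon$, then (1) has a global solution with datum $f^{\rm in}$. For $t\ge\varepsilon$ put $\Theta=\max(t,\sqrt{t/\varepsilon})$ and $N=\lfloor\kappa'\Theta\rfloor$. Then
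$$
\sup_x\big\|f(t)-\mathrm{CE}_N[Pf^\flat(t)]\big\|\le C\|f^{\rm in}\|_0\,e^{-c\Theta}.
$$

Part (b) assumes no analyticity. Data of size $\varepsilon$ at times $t\sim1/\varepsilon$ form the incompressible Navier–Stokes regime, and there the error is $O(e^{-c/\varepsilon})$. The existence statements are of a classical kind. The closure estimates are the new part.

### 2.4 Method

The starting point is the iteration of Kristiansen, Brøns and Starke [21] for slow manifolds and their fibers in analytic ODEs, which builds on work of Neishtadt and MacKay. At each step one inverts only the fast operator and postpones the differentiated term. A Cauchy estimate halves the error at the cost of $O(\varepsilon)$ in analytic width, so $O(1/\varepsilon)$ steps are available.

Here the slow variable is a function, and the slow vector field itself loses a derivative. A direct transcription would spend two Cauchy estimates per step, one in $x$ and one in $w$, and would not give the sharp bound. In Section 3 we avoid this by replacing differentiation in $w$ with differentiation in a formal time variable. In Section 6 we apply the halving iteration transversally to the slow manifold. The lower bound in Section 4 comes from solving the linearized iteration exactly along one Maxwellian flow.

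## 3. Formal solutions and the upper bound

We work with formal power series in $(t,x,\varepsilon)$ with coefficients in $X$.

**Lemma 5.** Let $\Psi$ be a formal series with small constant term $\Psi(0)$. If a formal series $G$ satisfies
$$
\varepsilon\mathcal DG+LG=2\Gamma(\Psi,G),\qquad PG|_{t=0}=0,
$$
then $G=0$.

*Proof.* Suppose $G\ne0$. Let $g$ be a nonzero coefficient, of $\varepsilon^nt^jx^\alpha$ say, with $(n,j,|\alpha|)$ lexicographically minimal. Applying $P$ to the equation gives $\partial_tPG=-P(v\cdot\nabla_xG)$. By minimality, this gives $Pg=0$ if $j\geq1$. If $j=0$, then $Pg=0$ by the initial condition.

By minimality again, the coefficient of $\varepsilon^nt^jx^\alpha$ in the equation reads $Lg=2\Gamma(\Psi(0),g)$. Since $g\in X^\perp$, this forces $g=0$, a contradiction. ∎

**Lemma 6.** Let $w^\circ\in\mathcal N[[x]]$ have small constant term. There is exactly one formal solution $\Phi$ of (1) with $P\Phi|_{t=0}=w^\circ$ and constant term $m(w^\circ(0))$. It satisfies
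$$
\Phi|_{t=0}=\sum_n\varepsilon^nf_n[w^\circ].\tag{4}
$$

*Proof.* The problem
$$
\partial_tw=-\sum_j\varepsilon^jP(v\cdot\nabla_xf_j[w]),\qquad w|_{t=0}=w^\circ,
$$
determines a formal series $w$, recursively in powers of $t$. Along $w$ we have $\partial_t=\sum\varepsilon^j\partial_t^{(j)}$. So (2) says that $\Phi=\sum\varepsilon^nf_n[w]$ solves (1), and (4) holds. For uniqueness, apply Lemma 5 to the difference of two solutions, with $\Psi$ their average. ∎

Write $\Phi=\sum\varepsilon^n\Phi_n(t,x)$. This is Hilbert's expansion with $\varepsilon$-independent initial moments.

**Proposition 7.** There are $\tau\in(0,1)$ and $C_0\ge1$ with the following property. If $w^\circ$ is holomorphic on $\Delta_1(0)$ and $\|w^\circ\|\le\delta$ with $\delta$ small, then every $\Phi_n$ converges for $|t|\le\tau/5$, $|x_i|\le1/10$, and there
$$
\|\Phi_n(t,x)\|\le16\,\delta\,C_0^n\,n!.\tag{5}
$$

*Proof.* For $G=\sum G_{j\alpha n}t^jx^\alpha\varepsilon^n$ define
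$$
\|G\|_*=\sum_{j,\alpha,n}\|G_{j\alpha n}\|\,\frac{j!\,\alpha!}{(j+|\alpha|+n)!}\;\tau^j\,2^{-|\alpha|}\,\tau^{2n}.
$$
This is a variant of the formal norms of Boutet de Monvel and Krée [22]. The series of finite norm form a Banach space.

For $\beta,\beta'\in\mathbb N^4$, Vandermonde's identity gives
$$
\frac{(\beta+\beta')!}{\beta!\,\beta'!}\le\binom{|\beta|+|\beta'|+n+n'}{|\beta|+n}.
$$
Taking $\beta=(j,\alpha)$, we see that the weights are submultiplicative. Therefore
$$
\|L^{-1}\Gamma(G,G')\|_*\le C\|G\|_*\|G'\|_* .
$$

Each of the operators $\varepsilon\partial_t$, $\varepsilon\partial_{x_i}$ and $\int_0^t\partial_{x_i}$ preserves the total degree $j+|\alpha|+n$. Checking on monomials shows that their norms are at most $\tau$, $2\tau^2$ and $2\tau$, respectively. The operators $Pv_i$, $L^{-1}P^\perp$ and $L^{-1}P^\perp v_i$ are bounded on $X$. Hence
$$
\Lambda G=-\int_0^tP(v\cdot\nabla_xG)\,dt-\varepsilon L^{-1}P^\perp\mathcal DG
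$$
has norm at most $C\tau$. Fix $\tau$ so that this is at most $1/4$.

Cauchy's inequalities give $\|w^\circ\|_*\le\delta\sum_\alpha2^{-|\alpha|}=8\delta$. For small $\delta$, the map
$$
G\mapsto w^\circ+\Lambda G+L^{-1}\Gamma(G,G)
$$
is therefore a contraction of the ball $\|G\|_*\le16\delta$. Let $G$ be its fixed point.

Applying $P$ to the fixed point equation gives $PG|_{t=0}=w^\circ$ and $P\mathcal DG=0$. Applying $L$ then gives (1). The constant term of $G$ and the vector $m(w^\circ(0))$ are both $O(\delta)$ solutions of $g=w^\circ(0)+L^{-1}\Gamma(g,g)$, so they are equal. By Lemma 6, $G=\Phi$.

Finally, the multinomial theorem gives
$$
\frac{j!\,\alpha!}{(j+|\alpha|+n)!}\ge\frac{5^{-j-|\alpha|-n}}{n!}.
$$
Thus $\|\Phi\|_*\le16\delta$ implies (5) with $C_0=5/\tau^2$. ∎

**Proof of Theorem 1.** Every monomial of $f_n$ has $n$ derivatives, so we may translate and rescale to $x_0=0$, $R=1$. By (4), the holomorphic functions $f_n[w]$ and $\Phi_n(0,\cdot)$ have the same Taylor series. Now apply (5).

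For arbitrary analytic fields, use (3) to arrange $w(x_0)=0$, and then take $R$ small. ∎

## 4. Divergence

Fix a real symmetric traceless matrix $S\ne0$, and put $b=(v\cdot Sv)\sqrt M\in X^\perp$. Define
$$
\gamma_1=1,\qquad\gamma_{n+1}=(3n-1)\gamma_n .
$$
Since $3n-1\ge n+1$, we have $\gamma_n\ge n!$.

**Proposition 8.** Let $w_s$ correspond to the fields $\rho=T=1$, $u=(I+sS)x$. Then for all $n\ge1$,
$$
\frac d{ds}\Big|_{s=0}f_n[w_s](0)=(-1)^n\gamma_n\,L^{-n}b .
$$

*Proof.* Let $\Phi^s$ be the formal solution with datum $w_s$. The datum is polynomial in $(x,s)$ and vanishes at $x=0$. By the construction in Lemma 6, each coefficient of $\Phi^s$ is a polynomial in $s$.

*The unperturbed flow.* Put $z=(1+t)v-x$, so that $\mathcal Dz=0$. This is Nikolskii's change of variables [23]. The function $M(z)$ is a Maxwellian in $v$ and solves free transport. By uniqueness,
$$
\Phi^0=M(v)^{-1/2}\big(M(z)-M(v)\big).
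$$
This is an $X$-valued holomorphic function of $(t,x)$ near $(0,0)$. There the operator
$$
\mathcal L=L-2\Gamma(\Phi^0,\cdot):X^\perp\to Y^\perp
$$
has a holomorphic inverse.

The series $G=\partial_s\Phi^s|_{s=0}$ solves
$$
\varepsilon\mathcal DG+\mathcal LG=0,\qquad PG|_{t=0}=P\big[M(v)^{-1/2}M(v-x)\,(v-x)\cdot Sx\big].\tag{6}
$$
By Lemma 5, this problem has only one formal solution. We now construct it.

*Building blocks.* Near $(t,x)=(0,0)$ define the holomorphic $X$-valued functions
$$
G_0=\frac{M(z)}{\sqrt{M(v)}}\,\frac{z\cdot Sx}{1+t},\qquad
B_0=\frac{M(z)}{\sqrt{M(v)}}\;z\cdot Sz,\qquad
B_n=(1+t)^{-4}\mathcal L^{-1}B_{n-1}.
$$
Here $B_0\in X^\perp$ because $S$ is traceless, so all $B_n$ are defined and lie in $X^\perp$. Also $B_n(0,0)=L^{-n}b$.

Since $z\cdot Sx$ is a collision invariant, $\mathcal LG_0=0$. Since $\mathcal D\big(x/(1+t)\big)=z/(1+t)^2$,
$$
\mathcal DG_0=(1+t)^{-2}B_0.\tag{7}
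$$

We claim that
$$
\mathcal DB_n=0\qquad(n\ge0).\tag{8}
$$
For small real $x$ and small $t>0$, set
$$
(Jg)(v)=\big(M(z)/M(v)\big)^{1/2}g(z).
$$
Because $t>0$, the prefactor has Gaussian decay in $v$. Thus $J$ maps $X$ to $X$ and $Y$ to $Y$. It preserves the condition $Pg=0$, since $1,z,|z|^2$ span the same space as $1,v,|v|^2$.

The hard-sphere kernel is translation invariant and homogeneous of degree one. Hence
$$
Q(F\circ z,\tilde F\circ z)=(1+t)^{-4}Q(F,\tilde F)\circ z ,
$$
which gives $\mathcal LJ=(1+t)^{-4}JL$. As $B_0=Jb$, induction yields $B_n=JL^{-n}b$.

So, for fixed $v$, $B_n$ depends on $(t,x)$ only through $z$, and is constant along free trajectories. This proves (8) for small real $x$ and $t>0$. By analyticity it holds near $(0,0)$.

*The solution.* Put
$$
G=G_0+\sum_{n\ge1}(-\varepsilon)^n\gamma_n(1+t)^{3n-1}B_n .
$$
It satisfies the initial condition in (6), because $PB_n=0$. In $\varepsilon\mathcal DG+\mathcal LG$, the coefficient of $\varepsilon^0$ is $\mathcal LG_0=0$. The coefficient of $\varepsilon$ is $\mathcal DG_0-(1+t)^{-2}B_0$, which vanishes by (7). For $n\ge1$, (8) shows that the coefficient of $\varepsilon^{n+1}$ is
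$$
(-1)^n\big[(3n-1)\gamma_n-\gamma_{n+1}\big](1+t)^{3n-2}B_n=0 .
$$
Thus $G$ solves (6). Evaluate at $t=0$, $x=0$ and use (4). ∎

For a matrix $A$ let $q_n(A)=S:\Pi_n[1,Ax,1](0)$. This is a homogeneous polynomial of degree $n$, and $q_n(I+sS)=\langle f_n[w_s](0),b\rangle$. Proposition 8 and Jensen's inequality for the spectral measure of $L$ give
$$
\Big|\frac d{ds}\Big|_{s=0}q_n(I+sS)\Big|=\gamma_n\langle L^{-n}b,b\rangle\ \ge\ n!\,\|b\|_H^2\left(\frac{\langle L^{-1}b,b\rangle}{\|b\|_H^2}\right)^n.\tag{9}
$$
The last ratio is positive by (G2).

To pass from this derivative to actual flows we use polynomial dependence on parameters, as Ilyashenko and Pérez-Marco did for normal forms [24]. We need two classical inequalities for a real polynomial $p$ of degree at most $n$.

* **Remez inequality** [25]. If $\mathcal B\subset\mathbb R^d$ is a convex body and $Z\subset\mathcal B$ has positive measure, then $\sup_{\mathcal B}|p|\le(4d|\mathcal B|/|Z|)^n\sup_Z|p|$.
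* **Bernstein's inequality.** In one variable, $|p|\le(1+\sqrt2)^n\sup_{[-1,1]}|p|$ on the complex unit disc. Hence, in two variables, every coefficient of $p$ has modulus at most $6^n\sup_{[-1,1]^2}|p|$.

**Proof of Theorem 2.** In this proof constants may depend on the fields and on $V$. Put
$$
p_n(\varphi)=S:\Pi_n[\rho,u+\varphi,T](x_0).
$$
By (3), $\Pi_n$ is a polynomial in the derivatives of $(\rho,u,T)$ whose coefficients depend only on $\rho$ and $T$. Each monomial contains $n$ derivatives. So $p_n$ is a polynomial on $V$ of degree at most $n$.

A term of degree exactly $n$ must be a product of $n$ first derivatives of $\varphi$. By (3), the part of $p_n$ of degree $n$ is therefore
$$
\rho(x_0)^{1-n}\,T(x_0)^{1-n/2}\,q_n(\nabla\varphi(x_0)).
$$

Choose $\varphi_0,\varphi_1\in V$ whose gradients at $x_0$ are $I$ and $S$. By (9), the coefficient of $y_0^{n-1}y_1$ in $p_n(y_0\varphi_0+y_1\varphi_1)$ has modulus at least $c^nn!$.

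Let $Z\subset V$ be bounded and of positive measure. Choose a ball $\mathcal B$ containing $Z$ and all $y_0\varphi_0+y_1\varphi_1$ with $|y_0|,|y_1|\le1$. The two inequalities give $c_Z>0$ such that
$$
\sup_Z|p_n|\ge c_Z^n\,n!\qquad\text{for every }n\ge1.\tag{10}
$$

Suppose $(|p_n|/n!)^{1/n}\to0$ on a set of positive measure. By Egorov's theorem, the convergence is uniform on a bounded subset $Z$ of positive measure. This contradicts (10). ∎

By (4), Theorem 2 also proves generic divergence of Hilbert's expansion at the initial time.

## 5. A linear estimate

Fix $a\in(0,1]$ with $2a\le\min(c_0,\inf\nu)$. For $\xi\in\mathbb R^3$ and $\lambda\ge-a$ consider
$$
\partial_sg+(L+i\xi\cdot v+\lambda)g=h,\qquad0\le s\le s_1,\tag{11}
$$
with $g(0)\in X$ and $h\in C([0,s_1];Y^\perp)$. Write $[g]_Z=\sup_s\|g(s)\|_Z$.

Multiplication by $e^{-s(\nu+i\xi\cdot v+\lambda)}$ is a strongly continuous semigroup on $X$. Its Duhamel integral maps $C([0,s_1];Y)$ to $C([0,s_1];X)$, because $\nu+\lambda\ge\nu/2$. Since $K$ is bounded on $X$, (11) has a unique solution in $C([0,s_1];X)\cap C^1([0,s_1];Y)$.

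**Lemma 9.** There are absolute constants $C$ and $\lambda_0\ge2$ such that:

1. If $\xi=0$ and $Pg(0)=0$, then $[g]_X\le C(\|g(0)\|+[h]_Y)$.
2. If $\lambda=\lambda_0|\xi|$, the same bound holds for all $\xi$ and $g(0)$.
3. Let $\mu=\min(|\xi|,1)>0$ and $\lambda=-a\theta\mu$, with $0\le\theta\le1$. If $\theta\le\mu$ or $\theta^2s_1\le1$, then $[g]_X\le C(\|g(0)\|+\mu^{-1}[h]_Y)$.

*Proof.* Duhamel's formula gives
$$
|g(s,v)|\le|g(0,v)|+\frac2{\nu(v)}\sup_{s'}|(Kg+h)(s',v)|.
$$
Use (G1), first from $H$ to $X_0$ and then from $X_1$ to $X_2$. This yields
$$
[g]_X\le C\big(\|g(0)\|+[h]_Y+[g]_H\big).
$$
It remains to bound $[g]_H$ in each case.

(1) Here $Pg=0$ for all $s$, and $L+\lambda\ge a$ on $\mathcal N^\perp$.

(2) If $\xi=0$, then $Pg$ is constant and (1) applies to $P^\perp g$. Let $\xi\ne0$. The operators $P(\xi\cdot v)$ and $(\xi\cdot v)P$ have norm at most $C_2|\xi|$ on $H$, for some $C_2\ge1$. Projecting (11) onto $\mathcal N$ gives
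$$
[Pg]_H\le\|g(0)\|_H+(C_2/\lambda_0)[g]_H .
$$
Pairing (11) with $g^\perp=P^\perp g$ and taking real parts gives
$$
\tfrac12\partial_s\|g^\perp\|_H^2+(c_0+\lambda_0|\xi|)\|g^\perp\|_H^2\le\big(\|h\|_H+C_2|\xi|\,\|g\|_H\big)\|g^\perp\|_H .
$$
Thus $[g^\perp]_H\le\|g(0)\|_H+[h]_H/c_0+(C_2/\lambda_0)[g]_H$. Take $\lambda_0=4C_2$ and add the two bounds.

(3) Either hypothesis gives $\theta\mu s\le\mu^2s+1$ for $s\le s_1$. By (G4), the semigroup of (11) then has norm at most $Ce^{-a\mu^2s}$ on $H$ for $s\le s_1$. This settles the case $|\xi|\ge1$.

If $|\xi|<1$, let $g_1$ solve $\partial_sg_1+(L+\lambda)g_1=h$ with $g_1(0)=0$. By (1), $[g_1]_X\le C[h]_Y$. The difference $g-g_1$ solves (11) with source $-i\xi\cdot v\,g_1$, whose $H$ norm is at most $C\mu[h]_Y$. Duhamel's formula gives
$$
[g-g_1]_H\le C\|g(0)\|_H+C\mu^{-1}[h]_Y .\qquad∎
$$

## 6. Proof of Theorem 3

Translate to $t_0=0$, $x_0=0$, and divide $t,x,\varepsilon,\ell$ by $R$. This preserves the equation and $\mathrm{CE}_N$, so we may assume $R=1$. Shortening the time interval, we may also assume $\ell\le\tau/10$; this only changes $c$.

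Set $\kappa=1/(eC_0)$. If $\varepsilon>1$, then $N=0$ and the claim follows from $\|f-m(Pf)\|\le C\delta$. So let $\varepsilon\le1$.

**Step 1: an approximate solution with the same final moments.** Apply Proposition 7 to $w^\circ=Pf(0,\cdot)$, which is bounded by $C\delta$. Put
$$
\tilde f=\sum_{n\le N}\varepsilon^n\Phi_n .
$$
By (4), $\tilde f(0)=\mathrm{CE}_N[Pf(0)]$. In particular, $P\tilde f(0)=Pf(0)$.

For $n\le N$ we have $\varepsilon^nC_0^nn!\le(\varepsilon C_0N)^n\le e^{-n}$. Hence $\|\varepsilon^n\Phi_n\|\le C\delta e^{-n}$ and $\|\tilde f\|\le C\delta$.

The residual of $\tilde f$ in (1) is
$$
\tilde E=\varepsilon^{N+1}\mathcal D\Phi_N-\sum_{\substack{j,k\le N\\ j+k>N}}\varepsilon^{j+k}\Gamma(\Phi_j,\Phi_k).
$$
Since $P\mathcal D\Phi=0$, we have $P\tilde E=0$. On $|t|\le\tau/10$, $x\in\Delta_{1/20}$, Cauchy's estimate gives
$$
\|\tilde E\|_Y\le C\delta(N+1)e^{-N}\le C\delta e^{-c/\varepsilon}.
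$$

**Step 2: the difference is controlled by $\varepsilon$ times its gradient.** Put $d=f-\tilde f$. For a function $g$ of $t\in[-\ell,0]$, define
$$
|g|_a=\sup_{-\ell\le t\le0}e^{at/\varepsilon}\|g(t)\|.
$$
Fix $x\in\Delta_{1/20}$. As in the Lyapunov–Perron method, we integrate the slow part backward and the fast part forward.

Since $Pd(0)=0$ and $P\mathcal Dd=0$,
$$
Pd(t)=\int_t^0P(v\cdot\nabla_xd)\,dt' .
$$
Because $e^{at/\varepsilon}\int_t^0e^{-at'/\varepsilon}dt'\le\varepsilon/a$, this gives
$$
|Pd|_a\le C\varepsilon\sum_i|\partial_{x_i}d|_a .
$$

The function $g=e^{at/\varepsilon}P^\perp d$ satisfies
$$
\varepsilon\partial_tg+(L-a)g=e^{at/\varepsilon}\Big[-\varepsilon P^\perp(v\cdot\nabla_xd)+\Gamma(f+\tilde f,d)+E-\tilde E\Big],
$$
and $\|g(-\ell)\|\le C\delta e^{-a\ell/\varepsilon}$. Lemma 9(1), with $s=(t+\ell)/\varepsilon$, gives
$$
|P^\perp d|_a\le C\varepsilon\sum_i|\partial_{x_i}d|_a+C\delta|d|_a+C\zeta,\qquad\zeta:=\delta e^{-c\ell/\varepsilon}+\vartheta .
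$$
For small $\delta_0$ the term $C\delta|d|_a$ can be absorbed. Thus, for an absolute constant $C_1$,
$$
|d|_a\le C_1\varepsilon\max_i|\partial_{x_i}d|_a+C_1\zeta .\tag{12}
$$

**Step 3: halving.** Let $\mathcal M(r)=\sup_{x\in\Delta_r}|d(\cdot,x)|_a$. By (12) and Cauchy's estimate,
$$
\mathcal M(r)\le\tfrac12\mathcal M(r+2C_1\varepsilon)+C_1\zeta\qquad\text{whenever }r+2C_1\varepsilon\le\tfrac1{20}.
$$
Starting at $r=1/40$, we can apply this $j=\lfloor1/(80C_1\varepsilon)\rfloor$ times. Since $\mathcal M(1/20)\le C\delta$, we obtain
$$
\mathcal M(1/40)\le C\delta\,2^{-j}+2C_1\zeta\le C\big(\delta e^{-c\ell/\varepsilon}+\vartheta\big).
$$
Finally $\|d(0,x)\|\le|d(\cdot,x)|_a$, which proves the theorem. ∎

## 7. Proof of Theorem 4

We solve (1) mode by mode, in norms of the form
$$
\|f\|_{(\phi)}=\sum_k\sup_te^{\phi(t,k)}\|\hat f(t,k)\|,\qquad\phi(t,k+l)\le\phi(t,k)+\phi(t,l).
$$
Subadditivity and (G3) bound $\Gamma(f,g)$, in the corresponding $Y$-valued norm, by $C\|f\|_{(\phi)}\|g\|_{(\phi)}$. For $\phi$ affine in $t$, the function $e^{\phi}\hat f(\cdot,k)$ obeys (11) with
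$$
s=t/\varepsilon,\qquad\xi=\varepsilon k,\qquad\lambda=-\varepsilon\partial_t\phi,\qquad h=e^\phi\,\widehat{\Gamma(f,f)}(k).
$$

### Part (a)

Let $\delta=\|f^{\rm in}\|_\sigma$. Following [6, 7], use a shrinking radius:
$$
\phi=(\sigma-\lambda_0t)|k|,\qquad0\le t\le\sigma/(2\lambda_0).
$$
By Lemma 9(2), the solution map for (1) is the sum of a term of norm at most $C\delta$ and a bounded quadratic map. For small $\delta_1$ it is a contraction of the ball of radius $2C\delta$.

The resulting solution is holomorphic and $O(\delta)$ on $|\operatorname{Im}x|<\sigma/2$. Apply Theorem 3 at each real $x_0$, with $R=\sigma/4$, $\ell=t\le R$ and $E=0$. This proves the upper bound for $t>0$. The case $t=0$ follows by continuity.

For the lower bound, fix a real compactly supported $g\in X^\perp$ with $\|g\|_H=1$, and put $\lambda_*=\langle Lg,g\rangle$. For small $y>0$, the solution with datum $yg$ is independent of $x$ and has $Pf=0$. By Lemma 9(1),
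$$
\|f(t)-ye^{-tL/\varepsilon}g\|\le Cy^2 .
$$
Jensen's inequality gives $\langle e^{-tL/\varepsilon}g,g\rangle\ge e^{-\lambda_*t/\varepsilon}$. For a given $t$, choose $y=y_0e^{-\lambda_*t/\varepsilon}$ with $y_0$ a small absolute constant. Then
$$
\|f(t)\|_H\ge\tfrac12y_0e^{-2\lambda_*t/\varepsilon}.
$$
The zero solution has the same moments. So any reconstruction rule errs by at least $ce^{-2\lambda_*t/\varepsilon}$ on one of the two.

### Part (b)

Let $\delta=\|f^{\rm in}\|_0$ and fix $t_1\ge\varepsilon$. Put
$$
\theta=\max\big(\varepsilon,\sqrt{\varepsilon/t_1}\big),\qquad\mu_k=\min(\varepsilon|k|,1),\qquad\phi=a\theta\mu_k\,t/\varepsilon .
$$
Then $\theta\le1$ and $\theta t_1/\varepsilon=\Theta$. The weight is subadditive in $k$. It is a growing radius of analyticity in the manner of Foias and Temam [26], cut off at the mean free path.

For $k\ne0$ we have $\mu_k\ge\varepsilon$, so Lemma 9(3) applies with $s_1=t_1/\varepsilon$. For $k=0$ we use Lemma 9(2). The quadratic part of the solution map now has norm at most $C/\varepsilon$. Since $\delta\le\delta_1\varepsilon$, contraction gives a solution on $[0,t_1]$ with $\|f\|_{(\phi)}\le2C\delta$.

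The same argument works with $\theta=0$, and the weighted ball lies inside the unweighted one. Hence the solutions for different $t_1$ agree and define a global solution. It satisfies
$$
\sum_ke^{a\Theta\mu_k/2}\sup_{t_1/2\le t\le t_1}\|\hat f(t,k)\|\le C\delta .\tag{13}
$$

For $t\in[t_1/2,t_1]$, (13) gives
$$
\|f-f^\flat\|\le C\delta e^{-a\Theta/2}\quad(x\text{ real}),\qquad\|f^\flat\|\le C\delta\quad(|\operatorname{Im}x|\le a\varepsilon\Theta/2).
$$
The residual of $f^\flat$ in (1) is
$$
E=\sum_{k,l}\Big(\mathbf 1_{|k+l|\le1/\varepsilon}-\mathbf 1_{|k|\le1/\varepsilon}\mathbf 1_{|l|\le1/\varepsilon}\Big)\,\Gamma\big(\hat f(k),\hat f(l)\big)\,e^{i(k+l)\cdot x},
$$
and $PE=0$. Every nonzero term has $|k+l|\le2/\varepsilon$ and $\mu_k+\mu_l\ge1$. So on $|\operatorname{Im}x|\le a\varepsilon\Theta/8$, (13) gives
$$
\|E\|_Y\le C\delta^2e^{a\Theta/4}e^{-a\Theta/2}=C\delta^2e^{-a\Theta/4}.
$$

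Apply Theorem 3 to $f^\flat$ at time $t_1$ and each real $x_0$, with $R=a\varepsilon\Theta/16$ and $\ell=t_1/2\ge R$. Together with the bound on $f-f^\flat$, this proves (b) with $\kappa'=\kappa a/16$. ∎

## 8. Scope

Theorem 2 is an almost-everywhere statement. Exceptional flows exist: for the isotropic expansion of Section 4, all corrections vanish. The theorem does not decide a prescribed single flow such as uniform shear.

Theorems 3 and 4 require small amplitude, although in Theorems 3 and 4(a) the smallness is independent of $\varepsilon$. They show that Boltzmann solutions obey the truncated constitutive law to exponential accuracy. They do not assert that the truncated fluid equations are well posed, or that an exactly invariant manifold exists.
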